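# Spectral gaps and Fourier decay for overlapping conformal systems that contract on average

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a uniform high-frequency spectral gap for the complex transfer operators of non-integrable $C^2$ conformal iterated function systems with arbitrary overlaps. The maps need only contract on average, there may be infinitely many of them, the weights may be Gibbs or place-dependent, and the dimension is arbitrary. This extends the theorem of Baker–Sahlsten and Algom–Rodriguez Hertz–Wang for finitely many uniform contractions of an interval with constant weights. The proof replaces Dolgopyat operators by an entropy argument on the space of trajectories. In dimension one we deduce polynomial Fourier decay. In particular, this decay holds for every stationary measure of a random walk by real-analytic circle diffeomorphisms with an exponential moment and no invariant measure, which extends a theorem of Li for Möbius maps.

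## 1. Introduction

### 1.1. Spectral gaps of transfer operators without uniform contraction

High-frequency bounds for complex transfer operators lie behind exponential mixing of flows [D], zero-free strips for zeta functions [N], exponential error terms in renewal theory [Li2] and Fourier decay of fractal measures [SS]. Dolgopyat's method, as developed by Naud [N] and Stoyanov [St], obtains such bounds from a Markov partition and a doubling measure. An overlapping iterated function system (IFS) need not have either.

Baker and Sahlsten [BS], and independently Algom, Rodriguez Hertz and Wang [AHW1], overcame this for finitely many uniform contractions of an interval with constant weights. They split the operator into random products of operators of separated subsystems. As noted in [BS], that splitting does not work for Gibbs measures. The Gibbs case is left open there, as is contraction on average. In this article we settle both, in every dimension.

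Let $I$ be the circle $\mathbb T=\mathbb R/\mathbb Z$ (so $d=1$) or a compact convex subset of $\mathbb R^d$ with non-empty interior. Let $(\mathbf A,m)$ be a standard Borel probability space. We are given the following data, all measurable in $a\in\mathbf A$.

- $C^2$ maps $\varphi_a:I\to I$ whose derivative is everywhere a non-zero multiple of an orthogonal matrix. Its norm is denoted by $|\varphi_a'|$.
- A compact metric space $Z$ of finite upper box dimension, and maps $\sigma_a:Z\to Z$ with Lipschitz constant at most $\inf|\varphi_a'|$. We give $X=Z\times I$ the maximum metric $\mathsf d$, write $\bar x$ for the $I$-coordinate of $x$, and put $T_a=\sigma_a\times\varphi_a$.
- Weights $p_a:X\to[0,\infty)$ with $\int p_a\,dm(a)\equiv1$ and $\sup_a\|p_a\|_{C^{\alpha_0}}<\infty$ for some $\alpha_0\in(0,1]$.

For $s=r+ib$ define
$$\mathcal L_sf(x)=\int p_a(x)\,|\varphi_a'(\bar x)|^s f(T_ax)\,dm(a).$$
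We use the norm $\|f\|_{\alpha,b}=\|f\|_\infty+|b|^{-\alpha}[f]_\alpha$, where $[f]_\alpha$ is the $\alpha$-Hölder constant.

Taking $Z$ to be a point gives constant or place-dependent probabilities. For Gibbs measures, take $\mathbf A$ finite, $m$ uniform, $Z=\mathbf A^{\mathbb N}$ with metric $\theta^{|z\wedge z'|}$ for a small $\theta$, $\sigma_az=az$, and $p_a(z,\bar x)=\#\mathbf A\cdot e^{\phi(az)}$. Here $\phi$ is any Hölder potential, normalised as usual so that $\sum_ae^{\phi(az)}=1$.

The operator $P=\mathcal L_0$ defines a Markov chain. From $x_{k-1}$, it picks a letter $a_k$ with law $p_a(x_{k-1})\,dm(a)$ and moves to $x_k=T_{a_k}x_{k-1}$. For the chain started at $x$, put
$$g_n=\varphi_{a_n}\circ\dots\circ\varphi_{a_1},\qquad D_n(x)=(\nabla\log|g_n'|)(\bar x).$$
When $d=1$, this is $D_n=g_n''/g_n'$. Our hypotheses are as follows.

- **(M)** *Moment.* Some positive power of $\Lambda(a)=4(1+\|\varphi_a'\|_\infty)(1+\||\varphi_a'|^{-1}\|_\infty)(1+\|\varphi_a''\|_\infty)$ is $m$-integrable.
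- **(C)** *Contraction on average.* Every stationary probability measure $\mu$ of the chain satisfies $\iint p_a(x)\log|\varphi_a'(\bar x)|\,dm\,d\mu<0$.
- **(NA)** *No atoms.* The projection $\bar\mu$ to $I$ of every stationary measure $\mu$ is non-atomic.
- **(NI)** *Non-integrability.* For every $x\in X$ and unit vector $v$, the random variable $\langle D_\infty(x),v\rangle$ is not almost surely constant.

Here $D_\infty=\lim D_n$, which exists almost surely under (M) and (C).

**Theorem 1.1.** *Assume (M), (C), (NA) and (NI). Let $\alpha>0$ be sufficiently small and let $\gamma>0$. Then there is $\rho_0\in(0,1)$ such that, for $|r|$ small enough and $|b|$ large enough,*
$$\|\mathcal L_s^nf\|_{\alpha,b}\lesssim\rho_0^n\,|b|^\gamma\,\|f\|_{\alpha,b}\qquad(n\in\mathbb N,\ f\in C^\alpha(X)).$$
*In particular, the spectral radius of $\mathcal L_s$ is at most $\rho_0$. If $\mathbf A$ is finite and the IFS is uniformly contracting, every $\alpha\le\alpha_0$ is allowed.*

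For a finite uniformly contracting IFS with attractor $K$, consider the Uniform Non-Integrability condition in the form of [BKS], which is implied by the form used in [BS].

- **(UNI)** For some $c>0$ and infinitely many $n$, there is $w\in K$ such that for every unit vector $v$, some $\mathbf a,\mathbf b\in\mathbf A^n$ satisfy $|\partial_v(\log|\varphi_{\mathbf a}'|-\log|\varphi_{\mathbf b}'|)(w)|\ge c$.

**Corollary 1.2.** *Consider a finite, uniformly contracting IFS of injective $C^2$ conformal maps which satisfies (UNI) and whose attractor is not a point. Then the hypotheses of Theorem 1.1 hold for all strictly positive Hölder weights, and in particular for all Gibbs weights.*

The case of constant weights with $d=1$, $\alpha=1$ and $\gamma=1/2$ is [BS, Theorem 1.1].

The idea of the proof is as follows. If $\mathcal L_{ib}^nf(x)$ is not small, we reweight the trajectories from $x$ so that phases are aligned at most times. This has a small entropy cost. Hence at most times we can resample the past of a trajectory, keep its future, and obtain a different trajectory that is also aligned. The two approach each other, and when their distance is about $1/|b|$, non-integrability prevents both from being aligned.

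*Remark 1.3.* The closest spectral gap theorems known to us, besides [BS, AHW1], are the following. Baker, Khalil and Sahlsten [BKS] treat Gibbs measures in $\mathbb R^d$ under strong separation. Algom, Rodriguez Hertz and Wang [AHW2] treat overlapping analytic uniform contractions in the plane with constant weights. They also twist by the rotation part, which we do not. Li [Li2] treats random walks on split semisimple Lie groups.

*Remark 1.4.* The comparison of phases at distance $1/|b|$ is Dolgopyat's [D]. The use of small Hölder exponents goes back to Le Page [LP], and (C) is the "mostly contracting" condition studied by Barrientos and Malicet [BM]. Combining the chain rule for relative entropy with Pinsker's inequality is a standard device, familiar from Raz's parallel repetition theorem [R].

### 1.2. Fourier decay in $C^2$ IFSs that contract on average

Following Jordan–Sahlsten [JS], Bourgain–Dyatlov [BD] and Sahlsten–Stevens [SS], polynomial Fourier decay for nonlinear self-conformal measures with overlaps was proved in [BS, AHW1]. Leclerc, Paukkonen and Sahlsten [LPS] extended it to Gibbs measures of countable, uniformly contracting $C^{1+\alpha}$ systems under a quantitative nonlinearity condition, and by inducing to several parabolic systems. Their method bypasses spectral gaps. We stay in the $C^2$ category, but need neither uniform contraction nor an inducing scheme.

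**Theorem 1.5.** *Let $d=1$ and assume (M), (C), (NA) and (NI). There is $c>0$ such that every stationary measure $\mu$ satisfies*
$$\Big|\int e^{-2\pi i\xi w}\,d\bar\mu(w)\Big|\lesssim|\xi|^{-c}\qquad(|\xi|\ge1),$$
*where $\xi\in\mathbb R$ if $I$ is an interval and $\xi\in\mathbb Z$ if $I=\mathbb T$.*

### 1.3. Random walks by circle diffeomorphisms

No diffeomorphism of the circle is a contraction. Nevertheless, Li [Li2] proved a spectral gap and polynomial Fourier decay for Zariski dense random walks on $\mathrm{SL}_2(\mathbb R)$ with an exponential moment, using sum-product estimates. For general diffeomorphisms, stationary measures are known to be Hölder regular [GKM] and, for finitely supported walks, exact dimensional [HJX]. We know of no earlier Fourier decay theorem in this generality. In the following result, nonlinearity does not have to be assumed.

**Theorem 1.6.** *Let $m$ be a probability measure on $\mathrm{Diff}^2(\mathbb T)$ satisfying (M), and suppose that the semigroup $\Gamma$ generated by its support preserves no probability measure. Assume that either*

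1. *every $\Gamma$-orbit is dense, or*
2. *every element of $\Gamma$ is real-analytic.*

*Then the operators $\mathcal L_sf=\int|g'|^s f\circ g\,dm(g)$ satisfy the conclusion of Theorem 1.1, and the Fourier coefficients of every stationary measure decay polynomially.*

Some assumption like (1) or (2) is needed. The maps $x/3$ and $x/3+2/9$ on $[0,1/3]$ extend to $C^\infty$ north–south diffeomorphisms with different repelling points. These have no common invariant measure, but they have a stationary Cantor measure with no Fourier decay.

**Organisation of the article.** Section 2 sets up the probabilistic notation and basic estimates. Section 3 proves Theorem 1.1, and Section 4 proves Theorem 1.5. Section 5 proves Corollary 1.2 and Theorem 1.6.

**Notation.** We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\sim g$ if $f\lesssim g\lesssim f$. Constants never depend on the starting point of the chain. The distance in $I$ is written $|w-w'|$, also on the circle.

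## 2. Probabilistic notations of $C^2$ IFSs

Throughout this section we assume (M) and (C). By Taylor's theorem, if $0<|w-w'|\le1/\Lambda(a)$, then
$$\Big|\log\frac{|\varphi_a'(w')|}{|\varphi_a'(w)|}\Big|\le\Lambda(a)|w-w'|,\qquad\Big|\log\frac{|\varphi_a(w)-\varphi_a(w')|}{|\varphi_a'(w)||w-w'|}\Big|\le\Lambda(a)|w-w'|.\tag{2.1}$$

We drive the chains from all starting points by one sequence of independent variables, using rejection sampling. Let $C_0=\sup_a\|p_a\|_{C^{\alpha_0}}$. Let $(U,\nu)$ be the space of sequences $u=(c_i,v_i)_{i\ge1}$ of independent variables, with $c_i$ of law $m$ and $v_i$ uniform on $[0,C_0]$. Given $x$, let $i$ be the first index with $v_i<p_{c_i}(x)$, and put
$$a(u,x)=c_i,\qquad\ell(u,x)=\min_{j\le i}|v_j-p_{c_j}(x)|.$$
Then $a(u,x)$ has law $p_a(x)\,dm(a)$. Since $i$ has mean $C_0$, we have $\nu(\ell\le t)\le2t$. Set
$$\Lambda(u,x)=\max\{\Lambda(a(u,x)),\,(2C_0/\ell(u,x))^{1/\alpha_0}\}.$$
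On the null set where $i$ does not exist, choose any letter and put $\Lambda(u,x)=\infty$. Then
$$a(u,y)=a(u,x)\quad\text{whenever }\mathsf d(x,y)\le1/\Lambda(u,x),\tag{2.2}$$
and $\sup_x\int\Lambda(u,x)^\kappa\,d\nu<\infty$ for some $\kappa\in(0,1]$.

Let $(\Omega,\mathbb P)=(U,\nu)^{\mathbb N}$, with points $\omega=(u_1,u_2,\dots)$ and $\mathcal F_n=\sigma(u_1,\dots,u_n)$. Starting from $x_0=x$, define
$$a_k=a(u_k,x_{k-1}),\quad x_k=T_{a_k}x_{k-1},\quad\Lambda_k=\Lambda(u_k,x_{k-1}),\quad\tau_k=\log|\varphi_{a_k}'(\bar x_{k-1})|,$$
and $S_n=\tau_1+\dots+\tau_n$. For another starting point $y$ and the same $\omega$, we write $y_k$, $\tau_k(y)$ and $S_n(y)$. Then
$$\mathcal L_s^nf(x)=\mathbb E[e^{sS_n}f(x_n)].$$
Also $\Lambda_k\ge4$ and $|\tau_k|\le\log\Lambda_k$. Successive conditioning and Jensen's inequality give a constant $C_1$ with
$$\mathbb E(\Lambda_1\cdots\Lambda_n)^t\le e^{C_1tn}\qquad(0\le t\le\kappa).\tag{2.3}$$

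The operator $P$ preserves continuous functions, and $\bar\tau(x)=\mathbb E\tau_1$ is continuous. We call a closed set *invariant* if the chain started in it almost surely stays in it. Supports of stationary measures are invariant.

**Lemma 2.1.** *Let $Y$ be closed and invariant, and fix a sign $\pm$ and $c\in\mathbb R$. Suppose that $\pm\int\bar\tau\,d\mu<c$ for every stationary $\mu$ on $Y$. Then for every small $t>0$, the quantity $\sup_{x\in Y}\mathbb Ee^{t(\pm S_n-cn)}$ decays exponentially in $n$.*

*Proof.* There is $n_0$ with $\sup_Y\mathbb E(\pm S_{n_0}-cn_0)<0$. Otherwise, a weak limit of measures $\frac1n\sum_{k<n}\delta_{x(n)}P^k$, for suitable $x(n)\in Y$, would contradict the assumption. By Taylor expansion and (2.3), $\sup_Y\mathbb Ee^{t(\pm S_{n_0}-cn_0)}<1$ for small $t>0$. Now iterate using the Markov property. ∎

By (C) and Lemma 2.1, there are $\alpha_1\le\kappa/2$ and $\beta>0$ such that
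$$\mathbb E(\Lambda_{k+1}e^{S_k})^{2\alpha}\lesssim e^{-6\alpha\beta k}\tag{2.4}$$
for $\alpha=\alpha_1$. By Jensen's inequality, this holds for all $\alpha\in(0,\alpha_1]$. We fix such an $\alpha$. Distortion after time $t$ is controlled by
$$R_t=\sum_{k\ge0}\Lambda_{t+k+1}\,e^{S_{t+k}-S_t+\beta k},\qquad R=R_0.$$
Since $2\alpha\le1$, (2.4) gives $\mathbb ER^{2\alpha}\lesssim1$.

**Lemma 2.2 (Distortion).** *If $\mathsf d(x,y)\le1/(4R)$, then the chains from $x$ and $y$ use the same letters, and for all $k\ge0$:*

1. $\mathsf d(x_k,y_k)\le2e^{S_k}\mathsf d(x,y)\le Re^{-\beta k}\mathsf d(x,y)$;
2. $|\tau_{k+1}(y)-\tau_{k+1}|\le2Re^{-\beta k}\mathsf d(x,y)$ *and* $|S_k(y)-S_k|\le2R\,\mathsf d(x,y)$;
3. $|\bar x_k-\bar y_k|=e^{S_k+\epsilon_k}|\bar x-\bar y|$ *with* $|\epsilon_k|\le2R\,\mathsf d(x,y)$.

*The same holds starting from time $t$, with $R_t$ in place of $R$.*

*Proof.* Suppose that the first $k$ letters agree and that (1) holds up to index $k$. Then
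$$\sum_{i\le k}\Lambda_{i+1}\mathsf d(x_i,y_i)\le2R\,\mathsf d(x,y)\le\tfrac12.$$
By (2.2), the next letters agree. Applying (2.1) at each step gives (2) and (3) up to step $k+1$. Finally, (3) and the Lipschitz bound on $\sigma_a$ give (1) at index $k+1$. ∎

By the chain rule, $D_n(x)=\sum_{k<n}g_k'(\bar x)^{\mathsf T}(\nabla\log|\varphi_{a_{k+1}}'|)(\bar x_k)$. Hence $D_\infty$ exists, and
$$|D_\infty(x)-D_n(x)|\le Re^{-\beta n}.\tag{2.5}$$
By Lemma 2.2, each $D_n(x)$ is continuous in probability as a function of $x$. By (2.5), so is $D_\infty(x)$. Therefore
$$\Upsilon(x,v)=\iint\min\{1,|\langle D_\infty(x,\omega)-D_\infty(x,\omega'),v\rangle|\}\,d\mathbb P(\omega)\,d\mathbb P(\omega')$$
is continuous on $X\times S^{d-1}$. Condition (NI) says that $\Upsilon>0$.

**Lemma 2.3 (Lasota–Yorke inequality).** *For $|r|\le\kappa/2$ we have $\|\mathcal L_s^nf\|_\infty\le e^{C_1|r|n}\|f\|_\infty$ and*
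$$[\mathcal L_s^nf]_\alpha\lesssim e^{C_1|r|n}\big((1+|b|)^\alpha\|f\|_\infty+e^{-\alpha\beta n}[f]_\alpha\big).$$
*For a finite uniformly contracting IFS and $\beta$ small, this holds for every exponent $\alpha\le\alpha_0$.*

*Proof.* The first bound follows from (2.3). Next, $|e^{sS_n}f(x_n)-e^{sS_n(y)}f(y_n)|$ is at most a constant times
$$(e^{rS_n}+e^{rS_n(y)})\,(R\,\mathsf d(x,y))^\alpha\big((1+|b|)^\alpha\|f\|_\infty+e^{-\alpha\beta n}[f]_\alpha\big).$$
This follows from Lemma 2.2 if $4R\,\mathsf d(x,y)\le1$, and is trivial otherwise. Take expectations and apply Cauchy–Schwarz.

In the finite uniformly contracting case, compositions of $n$ maps $T_a$ have Lipschitz constant $O(e^{-\beta n})$, and the functions $\log|g_n'|$ are uniformly Lipschitz. Moreover, the laws of $(a_1,\dots,a_n)$ from $x$ and from $y$ differ by $O(\mathsf d(x,y)^{\alpha_0})$ in total variation. Enlarge $C_1$ so that $|\tau_k|\le C_1$. Comparing the two sums over words term by term then gives the inequality. ∎

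**Lemma 2.4.** *There are finitely many ergodic stationary measures, and each is the only stationary measure on its support. Under (NA), for every $\delta>0$ there is $h>0$ such that $\sup_{x,w}\mathbb P(|\bar x_k-w|\le h)\le\delta$ for all large $k$.*

*Proof.* Lemma 2.3 with $s=0$ is the hypothesis of the Ionescu Tulcea–Marinescu theorem [ITM]. That theorem gives
$$P^k=\sum_{i=1}^l\lambda_i^k\Pi_i+O(\theta^k)\quad\text{on }C^\alpha(X),$$
where $\theta<1$, the $\lambda_i$ are distinct and of modulus one, $\lambda_1=1$, and the projections $\Pi_i$ have finite rank. Since $\Pi_i=\lim\frac1n\sum_{k<n}\lambda_i^{-k}P^k$, we have $|\Pi_if|\le\Pi_1f$ for $f\ge0$. Also, $f\mapsto\Pi_1f(x)$ is a stationary measure for each $x$.

Stationary measures satisfy $\mu=\mu\circ\Pi_1$, so they span a finite-dimensional space. The ergodic ones are mutually singular, hence finite in number. If $\mu$ is ergodic, then $\Pi_1f=\mu(f)$ holds $\mu$-almost everywhere, and so on all of $\operatorname{spt}\mu$. This gives uniqueness on the support.

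Finally, apply the decomposition to a bump function in the $I$-coordinate. We get
$$\mathbb P(|\bar x_k-w|\le h)\le l\max_\mu\bar\mu(B(w,2h))+O_h(\theta^k),$$
with the maximum over ergodic $\mu$. By (NA), the first term tends to $0$ with $h$, uniformly in $w$. ∎

**Lemma 2.5 (Large deviations).** *For every $\delta>0$ there are $M\ge e$ and $c>0$ such that for large $n$, outside an event of probability at most $e^{-cn}$,*
$$\#\{0\le t\le n:R_t>M\}\le\delta n,\qquad\sum_{j=1}^n\mathbf 1_{\{\Lambda_j>M\}}\log\Lambda_j\le\delta n.$$

*Proof.* Call an integer interval $[t,t+k]$ *bad* if
$$\Lambda_{t+k+1}e^{S_{t+k}-S_t}>M(1-e^{-\beta})e^{-2\beta k}.$$
This event is $\mathcal F_{t+k+1}$-measurable. By (2.4), its probability given $\mathcal F_t$ is $O(M^{-2\alpha}e^{-2\alpha\beta(k+1)})$.

If $R_t>M$, then some bad interval starts at $t$. So if the first inequality fails, a greedy choice gives disjoint bad intervals, starting in $[0,n]$, of total cardinality more than $\delta n$. Condition successively and sum over all such families. The probability of failure is at most
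$$e^{-\alpha\beta\delta n}\Big(1+O(M^{-2\alpha})\sum_{k\ge0}e^{-\alpha\beta(k+1)}\Big)^{n+1}.$$

For the second inequality, $\mathbb E[\exp(\alpha\mathbf 1_{\{\Lambda_j>M\}}\log\Lambda_j)\mid\mathcal F_{j-1}]\le1+O(M^{-\alpha})$. So it fails with probability at most $e^{-\alpha\delta n}(1+O(M^{-\alpha}))^n$. Both bounds are exponentially small when $M$ is large. ∎

## 3. Proof of the spectral gap theorem

In this section and the next we assume all four hypotheses.

### 3.1. Branching of trajectories under a tilted measure

An *$(\varepsilon,n)$-tilt* is a probability measure $\mathbb Q$ on $\Omega$ whose density with respect to $\mathbb P$ is $\mathcal F_n$-measurable and at most $e^{\varepsilon n}$. By Lemma 2.5, for every $\delta>0$ there is $M\ge1$ such that, for small $\varepsilon$ and large $n$, every $(\varepsilon,n)$-tilt satisfies
$$\sum_{t=0}^n\mathbb Q(R_t>M)\le\delta n.\tag{3.1}$$
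The next proposition takes the place of separation and doubling.

**Proposition 3.1.** *For every $h_0>0$ there are $h\in(0,1)$ and $\varepsilon>0$ such that the following holds for large $n$. Let $x\in X$, let $\mathbb Q$ be an $(\varepsilon,n)$-tilt, and let $G_1,\dots,G_n$ be events with $\sum_t\mathbb Q(G_t)\ge n/4$. Then there are $t$ and $\omega,\omega'\in G_t$, with the same coordinates after time $t$, such that $x_t=x_t(\omega)$ and $x_t'=x_t(\omega')$ satisfy*
$$h\le|\bar x_t-\bar x_t'|\le\mathsf d(x_t,x_t')\le h_0.$$

*Proof.* Let $\mathcal G_t=\sigma(u_i:i>t)$. Let $\mathbb Q_t$ be the law of two samples $\omega,\omega'$ of $\mathbb Q$ which share their coordinates after time $t$ and are conditionally independent given these coordinates.

Partition $X$ into $J$ Borel cells of diameter at most $h_0$. The $\mathbb Q_t$-probability that $\omega,\omega'\in G_t$ and that $x_t,x_t'$ lie in the same cell is
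$$\mathbb E_{\mathbb Q}\sum_{\text{cells }E}\mathbb Q(G_t\cap\{x_t\in E\}\mid\mathcal G_t)^2\ge\frac{\mathbb Q(G_t)^2}{J}.$$
Its average over $t$ is at least $1/(16J)$. With $\delta=1/(100J)$, it therefore suffices to prove
$$\frac1n\sum_{t=1}^n\mathbb Q_t(|\bar x_t-\bar x_t'|<h)\le5\delta.\tag{3.2}$$

Take $M$ from (3.1) and a finite $1/(4M)$-dense set $Y\subset X$. By Lemma 2.4, we can choose $h$ and then $k$ so that
$$Me^{-\beta k}\le h,\qquad\sup_{y,w}\mathbb P(|\bar y_k-w|\le3h)\le\delta/(\#Y)^2.$$
Let $\mathcal B\subset U^k\times U^k$ consist of the pairs of blocks for which there are $y,y'\in Y$ with $|\bar y_k-\bar y_k'|\le3h$, where $y$ is driven by the first block and $y'$ by the second. Then $(\nu^k\otimes\nu^k)(\mathcal B)\le\delta$.

Suppose that $t\ge k$ and $R_{t-k}\le M$. By Lemma 2.2, $x_t$ is within $h$ of the image of a point of $Y$ under the block $(u_{t-k+1},\dots,u_t)$. So if $R_{t-k}\le M$ for both samples and $|\bar x_t-\bar x_t'|<h$, their pair of blocks lies in $\mathcal B$.

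Let $\mathcal H_t$ be the relative entropy of the $\mathbb Q$-law of $(u_{t+1},\dots,u_n)$ with respect to $\nu^{n-t}$. Then $0=\mathcal H_n\le\dots\le\mathcal H_0\le\varepsilon n$. By the chain rule, the conditional law of the block given $\mathcal G_t$ has mean relative entropy $\mathcal H_{t-k}-\mathcal H_t$ with respect to $\nu^k$. The inequalities of Pinsker and Jensen show that the pair of blocks lies in $\mathcal B$ with $\mathbb Q_t$-probability at most
$$\delta+\sqrt{2(\mathcal H_{t-k}-\mathcal H_t)}.$$
Since $\sum_{t=k}^n(\mathcal H_{t-k}-\mathcal H_t)\le k\varepsilon n$, the left side of (3.2) is at most $k/n+2\delta+\delta+\sqrt{2k\varepsilon}$. This is at most $5\delta$ for small $\varepsilon$ and large $n$. ∎

### 3.2. A bound on the critical line

The main estimate is the following.

**Proposition 3.2.** *There is $\varepsilon>0$ such that for all large $b$, with $n=\lceil8\beta^{-1}\log b\rceil$,*
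$$\|\mathcal L_{ib}^nf\|_\infty\le e^{-\varepsilon n/2}\|f\|_{\alpha,b}\qquad(f\in C^\alpha(X)).$$

We first deduce the theorem from it.

*Proof of Theorem 1.1.* By complex conjugation we may assume $b>0$. Let $\|f\|_{\alpha,b}=1$. In the uniformly contracting case with $\alpha>\alpha_1$, we use Proposition 3.2 with exponent $\alpha_1$, noting that $\|f\|_{\alpha_1,b}\le3$.

Put $k=\lceil9\beta^{-1}\log b\rceil$. The operators $\mathcal L_{ib'}$ do not increase the supremum norm. So for large $b$, Proposition 3.2 gives $\|\mathcal L_{ib'}^kf\|_\infty\le e^{-\varepsilon k/3}$ whenever $|b'-b|\le1$.

For fixed $x$, the function $s\mapsto\mathcal L_s^kf(x)$ is holomorphic and bounded by $e^{C_1k}$ on the disc $|s-ib|\le\kappa/2$. Apply the two-constants theorem in each half of the disc. The harmonic measure of the semicircle seen from $r+ib$ is $O(|r|)$, so
$$\|\mathcal L_s^kf\|_\infty\le e^{-\varepsilon k/4}$$
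for $|r|$ below a threshold independent of $b$. Two applications of Lemma 2.3 now give
$$\|\mathcal L_s^{2k}f\|_{\alpha,b}\lesssim e^{C_1|r|k}\big(e^{-\varepsilon k/4}+e^{-\alpha\beta k}e^{C_1|r|k}\big).$$
Hence $\|\mathcal L_s^{2k}\|_{\alpha,b}\le e^{-2ck}$ for small $c>0$, small $|r|$ and large $b$. Divide an arbitrary $n$ by $2k$ and apply Lemma 2.3 to the remainder. This yields
$$\|\mathcal L_s^n\|_{\alpha,b}\lesssim e^{2k(C_1|r|+c)}e^{-cn}.$$
The first factor is $O(b^\gamma)$ when $c$ and $|r|$ are small enough. Take $\rho_0=e^{-c}$. ∎

### 3.3. Reduction to a cancellation lemma

Let $b$ and $n$ be as in Proposition 3.2, let $\|f\|_{\alpha,b}\le1$, and put $\vartheta=e^{-\alpha\beta/8}$. For $0\le j\le n$ let $F_j=\mathcal L_{ib}^{n-j}f$, and define majorants by
$$H_n=1,\qquad H_j=(1-\vartheta)|F_j|^2+\vartheta PH_{j+1}.$$
Since $|F_j|^2\le P|F_{j+1}|^2$, backward induction gives $H_j>0$ and
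$$|F_j|^2\le H_j,\qquad H_j\le PH_{j+1}\le\vartheta^{-1}H_j.\tag{3.3}$$

Given $N\ge1$ and $\delta>0$, we say that $x$ is *aligned at time* $j\le n-N$ if
$$P^NH_{j+N}(x)\le(1+\delta)H_j(x).$$

**Lemma 3.3 (Cancellation).** *There is $\eta\in(0,1)$ with the following property. For every $\eta'\in(0,\eta)$ there are $N$ and $\delta$ such that, for large $b$ and all $f$ and $j$, no two points with*
$$\eta'/b\le|\bar x-\bar y|\le\mathsf d(x,y)\le\eta/b$$
*are both aligned at time $j$.*

*Proof of Proposition 3.2.* Choose constants in the following order.

- Take $\eta$ from Lemma 3.3, and take $M$ so that (3.1) holds with right side $n/16$.
- Take $h$ from Proposition 3.1 with $h_0=1/(4M)$.
- By Lemma 2.5, take $L\ge1$ so that, outside an event of exponentially small probability,
$$\sum_{j=1}^n\mathbf 1_{\{\log\Lambda_j>L\}}\log\Lambda_j\le\frac n{100M}.\tag{3.4}$$
- Take $N$ and $\delta$ from Lemma 3.3 with $\eta'=he^{-L}\eta/2$.

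Finally, let $\varepsilon$ be small and $b$ large. By (3.3), it suffices to show that $H_0\le e^{-\varepsilon n}$. Suppose instead that $H_0(x)>e^{-\varepsilon n}$ for some $x$, and start the chain there.

**Step 1. A tilt under which most times are aligned.** Put $q_j=PH_{j+1}(x_j)/H_j(x_j)\in[1,\vartheta^{-1}]$. Define the Doob transform $\mathbb Q$ by
$$\frac{d\mathbb Q}{d\mathbb P}=\prod_{j=0}^{n-1}\frac{H_{j+1}(x_{j+1})}{PH_{j+1}(x_j)}=\frac1{H_0(x)}\prod_{j=0}^{n-1}q_j^{-1}.$$
Each factor of the first product has conditional mean one. The second expression then shows that $\mathbb Q$ is an $(\varepsilon,n)$-tilt. Relative entropy is non-negative, so
$$\mathbb E_{\mathbb Q}\sum_{j<n}\log q_j\le-\log H_0(x)\le\varepsilon n.$$
The definition of $\mathbb Q$ also gives
$$\frac{P^NH_{j+N}(x_j)}{H_j(x_j)}=\mathbb E_{\mathbb Q}[q_j\cdots q_{j+N-1}\mid\mathcal F_j].$$
Moreover, $0\le q_j\cdots q_{j+N-1}-1\le\vartheta^{-N}\sum_{i=j}^{j+N-1}\log q_i$. By Markov's inequality,
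$$\mathbb E_{\mathbb Q}\#\{j\le n-N:x_j\text{ is not aligned at time }j\}\le\delta^{-1}N\vartheta^{-N}\varepsilon n.\tag{3.5}$$

**Step 2. Many good branching times.** For every $\omega$ and every interval $W$ of length $|W|\ge1$,
$$\#\{t:R_t\le M,\ S_t\in W\}\le2M|W|.\tag{3.6}$$
Indeed, suppose that $|W|=1$ and let $t$ be the first time counted. Each time counted contributes at least $4/e>1$ to $R_t$, so there are at most $M$ of them. In general, cover $W$ by unit intervals.

Put $\Theta=\log(b/\eta)$. For $1\le t\le n/2$, let $G_t$ be the event that

1. $R_t\le M$;
2. $\Theta\le S_t-S_j\le\Theta+L$ for some $j\in(t,n-N]$;
3. $x_j$ is aligned at time $j$ whenever $j\le n-N$ and $\Theta-1\le S_t-S_j\le\Theta+L+1$.

Let $G_t$ be empty for $t>n/2$. By the choice of $M$, the $\mathbb Q$-expected number of $t$ for which (1) fails is at most $n/16$.

Suppose that (1) holds, and let $j>t$ be the first time with $S_t-S_j\ge\Theta$. Since $e^{S_{t+k}-S_t}\le Me^{-\beta k}$, we have
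$$j\le t+\beta^{-1}(\Theta+\log M)+1\le n-N$$
for large $b$. Also $S_t-S_j\le\Theta+\log\Lambda_j$. So if (2) fails, then $\log\Lambda_j>L$. By (3.6), each such $j$ arises from at most $2M\log\Lambda_j$ times $t$. For small $\varepsilon$, (3.4) holds with $\mathbb Q$-probability tending to one. Hence the expected number of $t$ satisfying (1) but not (2) is at most $n/16$.

By (3.6) again, each non-aligned time violates (3) for at most $2M(L+2)$ times $t$ satisfying (1). By (3.5), for small $\varepsilon$ the expected number of $t$ satisfying (1) but not (3) is at most $n/16$. Therefore
$$\sum_t\mathbb Q(G_t)\ge\lfloor n/2\rfloor-3n/16\ge n/4.$$

**Step 3. Two aligned points.** Take $t$ and $\omega,\omega'\in G_t$ from Proposition 3.1, and take $j$ from (2) for $\omega$. Lemma 2.2, applied from time $t$, gives
$$\mathsf d(x_j,x_j')\le\frac{2e^{-\Theta}}{4M}\le\frac\eta b,\qquad|\bar x_j-\bar x_j'|\ge e^{-\Theta-L-1/2}h\ge\frac{\eta'}b.$$
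It also shows that the values of $S_t-S_j$ at $\omega$ and $\omega'$ differ by at most $1/2$. By (3), both $x_j$ and $x_j'$ are aligned at time $j$. This contradicts Lemma 3.3. ∎

### 3.4. Cancellation at scale $1/b$ (proof of Lemma 3.3)

We need a regularity estimate relative to the majorant, and a quantitative form of (NI).

**Lemma 3.4.** *For all $j\le n$ and $x,y\in X$,*
$$|F_j(x)-F_j(y)|\lesssim(b\,\mathsf d(x,y))^\alpha H_j(x)^{1/2}.$$

*Proof.* Put $\varrho=(b\,\mathsf d(x,y))^\alpha$. For $k\le n$ we have $b^{-\alpha}\lesssim\vartheta^k$, by the choice of $n$. Using Lemma 2.2 when $4R\,\mathsf d(x,y)\le1$, and the trivial bound otherwise, we obtain
$$|e^{ib\tau_{k+1}(y)}-e^{ib\tau_{k+1}}|+|f(y_k)-f(x_k)|\lesssim R^\alpha\varrho\,(e^{-\alpha\beta k}+b^{-\alpha})\lesssim R^\alpha\varrho\,\vartheta^k.\tag{3.7}$$

Let $W_k=\mathbb E[e^{ibS_k(y)}F_{j+k}(x_k)]$, so that $W_0=F_j(x)$. Since $F_{j+k}=\mathcal L_{ib}F_{j+k+1}$, conditioning on $\mathcal F_k$ gives
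$$W_{k+1}-W_k=\mathbb E\big[e^{ibS_k(y)}(e^{ib\tau_{k+1}(y)}-e^{ib\tau_{k+1}})F_{j+k+1}(x_{k+1})\big].$$
By (3.3), $\mathbb E|F_{j+k+1}(x_{k+1})|^2\le\vartheta^{-k-1}H_j(x)$. Cauchy–Schwarz and (3.7) give
$$|W_{k+1}-W_k|\lesssim\varrho\,\vartheta^{k/2}H_j(x)^{1/2}.$$
Finally, $|W_{n-j}-F_j(y)|\lesssim\varrho\,\vartheta^{n-j}\le\varrho H_j(x)^{1/2}$, because $H_j\ge\vartheta^{n-j}$. Summing over $k$ proves the lemma. ∎

**Lemma 3.5.** *There are $c_0>0$ and $M_1\ge1$ with the following property. Let $N$ be large, let $\mathsf d(x,y)$ be small enough in terms of $N$, and put $\Delta=S_N(y)-S_N$. Then with probability at least $c_0$, two independent samples $\omega,\omega'$ of $\mathbb P$ both have $R\le M_1$ and satisfy*
$$|\Delta(\omega)-\Delta(\omega')|\ge c_0|\bar x-\bar y|.$$

*Proof.* By (NI) and compactness, $\Upsilon\ge8c_0$ for some $c_0>0$. Write $\bar y-\bar x=|\bar x-\bar y|v$ with $|v|=1$. With probability at least $4c_0$,
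$$|\langle D_\infty(x,\omega)-D_\infty(x,\omega'),v\rangle|\ge4c_0.$$
Choose $M_1$ with $\sup_x\mathbb P(R>M_1)\le c_0$, and let $N$ satisfy $2M_1e^{-\beta N}\le c_0$.

If $R\le M_1$ and $\mathsf d(x,y)\le1/(4M_1)$, the two chains use the same letters. Hence
$$|\Delta-\langle D_N(x),\bar y-\bar x\rangle|\le\operatorname{osc}\cdot|\bar x-\bar y|,$$
where $\operatorname{osc}$ is the modulus of continuity of $\nabla\log|g_N'|$ on $I$ at scale $\mathsf d(x,y)$. For each word, this modulus tends to $0$ with the scale. The law of the word is at most $C_0^Nm^N$. So $\mathbb P(\operatorname{osc}>c_0)\le c_0/2$ at small scales, uniformly in $x$.

Discard the events $R>M_1$ and $\operatorname{osc}>c_0$ for both samples. Probability at least $c_0$ remains. On the remaining event, (2.5) gives
$$|\Delta(\omega)-\Delta(\omega')|\ge(4c_0-c_0-2c_0)|\bar x-\bar y|.\qquad∎$$

*Proof of Lemma 3.3.* Put $\eta=1/(4M_1)$. Suppose that $x$ and $y$ are as in the statement and are both aligned. By symmetry, assume $H:=H_j(x)\ge H_j(y)$. Let $B=\{R\le M_1\}$, and let $\|\cdot\|_2$ be the norm of $L^2(\mathbb P)$.

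For $N$ large and $b$ large in terms of $N$, Lemma 3.5 applies. On its event, Lemma 2.2 gives $c_0\eta'\le b|\Delta(\omega)-\Delta(\omega')|\le1$, and so $|e^{ib\Delta(\omega)}-e^{ib\Delta(\omega')}|\ge c_0\eta'/2$. By the triangle inequality in $L^2(\mathbb P\otimes\mathbb P)$,
$$\|(e^{ib\Delta}-z)\mathbf 1_B\|_2\ge c_0^{3/2}\eta'/4\qquad\text{for every }z\in\mathbb C.\tag{3.8}$$

On the other hand, alignment and (3.3) give $PH_{j+1}(x)\le(1+\delta)H$. By the definition of $H_j$,
$$|F_j(x)|^2\ge\Big(1-\frac{\vartheta\delta}{1-\vartheta}\Big)H\ge\frac H2$$
for small $\delta$. The variable $V_x=e^{ibS_N}F_{j+N}(x_N)$ has mean $F_j(x)$ and second moment at most $(1+\delta)H$. Hence $\|V_x-F_j(x)\|_2^2\lesssim\delta H$. In the same way, $\|V_y-F_j(y)\|_2^2\lesssim\delta H$.

On $B$ we have $b\,\mathsf d(x_N,y_N)\le e^{-\beta N}$. So Lemma 3.4 gives
$$|V_y-e^{ib\Delta}V_x|=|F_{j+N}(y_N)-F_{j+N}(x_N)|\lesssim e^{-\alpha\beta N}H_{j+N}(x_N)^{1/2}.$$
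Since $\mathbb EH_{j+N}(x_N)\le2H$, these estimates combine to give
$$\|(e^{ib\Delta}F_j(x)-F_j(y))\mathbf 1_B\|_2\lesssim(\sqrt\delta+e^{-\alpha\beta N})H^{1/2}.$$
The implied constant does not depend on $N$, $\delta$ or $b$. Dividing by $|F_j(x)|$ contradicts (3.8) once $N$ is large and $\delta$ is small in terms of $\eta'$. ∎

This completes the proof of Theorem 1.1.

## 4. Proof of the Fourier decay theorem

We first need a Frostman bound. For independent random diffeomorphisms such a bound is proved in [GKM]. In our setting it follows from Proposition 3.1.

**Lemma 4.1.** *There is $\kappa_1>0$ such that $\bar\mu(B(w,\varrho))\lesssim\varrho^{\kappa_1}$ for every stationary $\mu$, every $w$ and every $\varrho>0$.*

*Proof.* By (2.3), there is $C>0$ such that $\Lambda_1\cdots\Lambda_n\le e^{Cn}$ outside an event of probability at most $e^{-n}$. Take $M$ from (3.1) with $\delta=1/2$, and $h$ from Proposition 3.1 with $h_0=1/(4M)$. Let $\varepsilon$ be small, let $n$ be large, and let $B$ be a ball of radius $e^{-(C+1)n}$.

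Suppose that $\mathbb P(\bar x_n\in B)\ge e^{-\varepsilon n}$ for some $x$. Conditioning on this event gives an $(\varepsilon,n)$-tilt. Proposition 3.1 applies to the events
$$G_t=\{\bar x_n\in B,\ \Lambda_1\cdots\Lambda_n\le e^{Cn},\ R_t\le M\}.$$
By Lemma 2.2(3), it produces two points of $B$ at distance at least $he^{-Cn}/2$. This is impossible for large $n$.

So $\mathbb P(\bar x_n\in B)<e^{-\varepsilon n}$ for all $x$. Integrating against $\mu$ gives $\bar\mu(B)\le e^{-\varepsilon n}$. ∎

As in [Li1, AHW1], we use Cauchy–Schwarz and linearisation to pass from the Fourier transform to the distribution of the derivative. We then apply the spectral gap at a fixed time, in place of a renewal theorem.

*Proof of Theorem 1.5.* By Lemma 2.4, we may assume that $\mu$ is ergodic. Put $Y=\operatorname{spt}\mu$ and $\lambda=-\int\bar\tau\,d\mu>0$. By Lemmas 2.1 and 2.4, for every $\eta>0$,
$$\sup_{x\in Y}\mathbb P(|S_n+\lambda n|>\eta n)\lesssim e^{-cn}.\tag{4.1}$$
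Here and below, $c>0$ may depend on $\eta$.

Let $D$ exceed the upper box dimension of $X$, and fix $k\ge1$ with $k\kappa_1\ge D+1$. Let $\eta>0$ be small. Given a large $|\xi|$, choose $n$ with
$$|\xi|\sim e^{(2\lambda+(k+3)\eta)n},$$
and put $\delta=e^{-\eta n}$. It suffices to obtain a bound that is exponentially small in $n$.

**Step 1. Reduction to nearby pairs.** Partition $Y$ into $O(\delta^{-D})$ Borel cells $E$ of diameter at most $\delta$. Ignoring null cells, define the probability measure $\mu^{(2)}=\sum_E\mu(E)^{-1}\mu|_E\otimes\mu|_E$. Stationarity and Cauchy–Schwarz give
$$\Big|\int e^{-2\pi i\xi w}d\bar\mu\Big|^2=\Big|\mathbb E\int e^{-2\pi i\xi\bar x_{2n}}d\mu(x)\Big|^2\le\int\mathbb E\cos(2\pi\xi|\bar x_{2n}-\bar y_{2n}|)\,d\mu^{(2)}(x,y).$$
By Lemma 4.1, the pairs with $|\bar x-\bar y|<\delta^k$ have mass $O(\delta^{k\kappa_1-D})=O(\delta)$. So fix $x,y\in Y$ with $\delta^k\le|\bar x-\bar y|\le\mathsf d(x,y)\le\delta$.

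Outside an event of probability $O(e^{-cn})$, we have $R\le1/(4\delta)$ and $|S_n+\lambda n|\le\eta n$. Lemma 2.2 then gives
$$\tfrac12e^{-(\lambda+(k+1)\eta)n}\le|\bar x_n-\bar y_n|\le\mathsf d(x_n,y_n)\le2e^{-\lambda n}.\tag{4.2}$$
From now on we condition on $\mathcal F_n$, and assume (4.2) and $x_n\in Y$.

**Step 2. Linearisation.** Put $\zeta=2\pi|\xi||\bar x_n-\bar y_n|$ and $S=S_{2n}-S_n$. By (4.2),
$$e^{\eta n}\lesssim\zeta e^t\lesssim e^{(k+4)\eta n}\qquad\text{whenever }|t+\lambda n|\le\eta n+1.\tag{4.3}$$
Outside an event of conditional probability $O(e^{-cn})$, we have $R_n\le e^{\eta n}$ and $|S+\lambda n|\le\eta n$. Take $\eta<\lambda/(k+5)$. Lemma 2.2(3) then gives
$$2\pi|\xi||\bar x_{2n}-\bar y_{2n}|=\zeta e^S+O(e^{((k+5)\eta-\lambda)n}).$$

Let $\chi$ be a smooth cutoff with $\|\chi\|_{C^2}\lesssim1$, equal to $1$ for $|t+\lambda n|\le\eta n$ and to $0$ for $|t+\lambda n|\ge\eta n+1$. Put $\Psi(t)=\chi(t)\cos(\zeta e^t)$ and $\widehat\Psi(b)=\int\Psi(t)e^{-ibt}\,dt$. Up to an error $O(e^{-cn})$, the conditional expectation of the cosine is
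$$\mathbb E[\Psi(S)\mid\mathcal F_n]=\frac1{2\pi}\int\widehat\Psi(b)\,\mathcal L_{ib}^n1(x_n)\,db.\tag{4.4}$$

**Step 3. Applying the spectral gap.** Write $\cos(\zeta e^t)=(\zeta e^t)^{-1}\frac{d}{dt}\sin(\zeta e^t)$ and integrate by parts. By (4.3),
$$|\widehat\Psi(b)|\lesssim(1+|b|)\,ne^{-\eta n}.$$
We also have
$$|\widehat\Psi(b)|\le b^{-2}\|\Psi''\|_{L^1}\lesssim b^{-2}ne^{2(k+4)\eta n}.$$

Let Theorem 1.1 hold with $\gamma=1/2$ for $|b|\ge b_0$. For $|b|<b_0$, use the first bound and $|\mathcal L_{ib}^n1|\le1$. For $|b|\ge b_0$, use the second bound and the theorem. Then (4.4) is
$$O\big(ne^{-\eta n}+n\rho_0^ne^{2(k+4)\eta n}\big).$$
This is exponentially small once $2(k+4)\eta<\log(1/\rho_0)$. ∎

## 5. Gibbs measures and circle diffeomorphisms

It remains to verify the hypotheses in the two applications. Assume (M) and (C), and let $X_0$ be the set of $x$ with $\Upsilon(x,v)=0$ for some unit vector $v$. This set is closed, and (NI) says that it is empty. The identity
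$$D_\infty(x,\omega)=(\nabla\log|\varphi_{a_1}'|)(\bar x)+\varphi_{a_1}'(\bar x)^{\mathsf T}D_\infty\big(x_1,(u_2,u_3,\dots)\big)$$
and Fubini's theorem show that $X_0$ is invariant.

When $d=1$, the almost sure value $\psi(x)$ of $D_\infty(x)$ is a continuous function on $X_0$. For each $x\in X_0$ and almost every letter $a$ chosen at $x$,
$$\psi(x)=\frac{\varphi_a''(\bar x)}{\varphi_a'(\bar x)}+\varphi_a'(\bar x)\,\psi(T_ax).\tag{5.1}$$

*Proof of Corollary 1.2.* Conditions (M) and (C) are immediate.

For (NA), choose two words of the same length $l$ whose maps have disjoint images. This is possible because $K$ is not a point. Run the stationary chain for $k$ blocks of $l$ letters, and reveal the blocks from last to first. The functions $\log p_a$ are Hölder and the system contracts uniformly, so the probabilities of a word from any two starting points are uniformly comparable. Hence, given the later blocks, each value of a block has probability at least some $c>0$. By injectivity, at least one of our two words is incompatible with $\bar x_{kl}=w$. Thus $\bar\mu(\{w\})\le(1-c)^k$ for all $k$.

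Suppose that $X_0\ne\emptyset$. It is closed and invariant under every $T_a$, so its projection contains $K$. Take $x\in X_0$ and $v$ with $\Upsilon(x,v)=0$. The series for $\langle D_\infty(x),v\rangle$ has tails $O(e^{-\beta n})$, uniformly over all sequences of letters. It is almost surely constant, and the law of the letters has full support, so it is constant on $\mathbf A^{\mathbb N}$. Therefore
$$|\partial_v(\log|\varphi_{\mathbf a}'|-\log|\varphi_{\mathbf b}'|)(\bar x)|\lesssim e^{-\beta n}\qquad\text{for all }\mathbf a,\mathbf b\in\mathbf A^n.$$
This contradicts (UNI). ∎

*Proof of Theorem 1.6.* Take $Z$ to be a point, $\mathbf A=\operatorname{spt}m$ and $p_a\equiv1$.

If a stationary measure had atoms, those of maximal mass would form a finite $\Gamma$-invariant set. That set would carry an invariant probability measure. So (NA) holds.

For (C) we use Malicet's theorem [Ma, Theorem A]: *for a random walk by circle homeomorphisms with no invariant probability measure, there is $q<1$ such that for every $x$, almost surely, some neighbourhood $J$ of $x$ satisfies $\operatorname{diam}g_n(J)\le q^n$ for all $n$.* By (M), $\sum_k\Lambda(a_{k+1})q^k<\infty$ almost surely. So the maps $g_n$ have bounded distortion on an arc around $x$, and $\limsup S_n/n\le\log q$. Birkhoff's theorem gives (C).

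Suppose that $X_0\ne\emptyset$. By continuity and the chain rule, every $g\in\Gamma$ maps $X_0$ into itself, and (5.1) becomes
$$\psi=g''/g'+g'\cdot\psi\circ g\quad\text{on }X_0.\tag{5.2}$$

In case (1) we have $X_0=\mathbb T$. A change of variables gives $\int|g''/g'|\le2\|\psi\|_{L^1}$. Since $|g'|=1$ somewhere, it follows that $|g'|\ge e^{-2\|\psi\|_{L^1}}$ for every $g\in\Gamma$. This contradicts (C).

In case (2), let $Y\subset X_0$ be a minimal non-empty closed invariant set. It is the support of a stationary measure, so by (NA) it has no isolated points. Call $(B,h)$ a *chart* if $B$ is an open arc, $h:B\to\mathbb R$ is an analytic diffeomorphism onto $\mathbb R$, and $h''/h'=\psi$ on $Y\cap B$.

We first construct a chart meeting $Y$. By Poincaré recurrence and Lemma 2.2, some element of $\Gamma$ maps a closed arc centred in $Y$ into itself, with derivative at most $1/2$ in modulus. Its square $g$ preserves orientation and has a fixed point $w\in Y$ with $0<g'(w)<1$. Let $B$ be the immediate basin of $w$. The Koenigs linearisation extends to an analytic diffeomorphism $h:B\to\mathbb R$ with $h\circ g=g'(w)h$. Differentiating shows that $h''/h'$ satisfies (5.2) for this $g$. Hence on $Y\cap B$,
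$$\psi-h''/h'=(g^k)'\cdot(\psi-h''/h')\circ g^k\longrightarrow0.$$
So $(B,h)$ is a chart.

By (5.2), if $(B,h)$ is a chart and $g\in\Gamma$, then $(g^{-1}B,h\circ g)$ is a chart. By minimality, every $y\in Y$ therefore lies in a chart.

Suppose that $y\in Y$ lies in two charts $(B_1,h_1)$ and $(B_2,h_2)$. The analytic functions $h_1''/h_1'$ and $h_2''/h_2'$ agree on a set accumulating at $y$. So $h_2=A\circ h_1$ near $y$ for an invertible affine map $A$. The analytic maps $h_1^{-1}$ and $h_2^{-1}\circ A$ from $\mathbb R$ to $\mathbb T$ agree on an interval, hence everywhere. Thus $B_1=B_2$.

So each $y\in Y$ lies in a unique chart domain $B_y$, and $g(B_y)=B_{g(y)}$ for $g\in\Gamma$. By compactness, there are only finitely many of these arcs. Their endpoints form a finite non-empty $\Gamma$-invariant set, which is a contradiction.

In both cases (NI) holds, and Theorems 1.1 and 1.5 apply. ∎

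*Remark 5.1.* Theorem 1.1 also covers the parabolic Lyons system $\{x/(1+x),\,(x+t)/(1+x+t)\}$ on $[0,1]$, for $t>0$ and constant positive weights. This system is pictured in [BS] but is not uniformly contracting. Its Fourier decay is treated in [LPS].

Condition (C) holds because both derivatives are at most $1$ and the second is strictly less than $1$. Condition (NA) holds because an atom of maximal mass would be a common fixed point. Finally, a non-empty $X_0$ would contain $0$, where (5.1) for the first map reads $\psi(0)=-2+\psi(0)$.
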